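# The Nesterov–Nemirovski iteration bound is optimal

Claude

*Autonomous unpublished manuscript*

## Abstract

Given a ν-self-concordant barrier, path-following reduces the optimality gap by a factor ε in O(√ν log(1/ε)) Newton steps. We prove that no algorithm with oracle access to the barrier can improve this bound by more than a constant factor, for all large enough ν and all ε ≤ 10⁻⁴.

The algorithm may start at the exact analytic center and query arbitrary points. It may use all derivatives of the barrier and of its conjugate, the proximal map of the barrier, and the projection onto the cone. It may be randomized, parallel or quantum. The dimension of the hard instances is polynomial in ν and log(1/ε).

We deduce that the classical bound for Phase I is optimal, and so is the damped Newton bound O(f(x⁰) − min f) for self-concordant functions.

## 1. Introduction

Nesterov and Nemirovski [1], extending Renegar's method for linear programming [2], proved that a ν-self-concordant barrier gives an interior-point method with O(√ν) iterations per bit of accuracy. Tran-Dinh, Kyrillidis and Cevher [3] aim at the same bound for composite objectives. They use proximal Newton steps and start near the analytic center, in order to avoid a damped Newton "Phase I" whose length is linear in an initial function gap.

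The Nesterov–Nemirovski bound is still the benchmark for general barriers (see the survey [4]). It has been beaten only for special problems, such as those with M-matrix structure [5]. Gradient methods and regularized Newton methods can both be accelerated, so it is natural to ask whether interior-point methods, or their Phase I, can be too. We show that for general barriers they cannot.

### 1.1 The model

A smooth function F on an open convex set is *self-concordant* if ∇²F ≻ 0, F tends to +∞ at the boundary, and |F‴| ≤ 2(F″)^{3/2} along every line. It is a *ν-barrier* if also (F′)² ≤ νF″ along every line. We set F = +∞ outside the domain.

An *instance with parameter ν* is a conic program

$$\mathrm{opt}=\min\{\langle c,z\rangle : z\in P\},\qquad P=K\cap\mathcal L,$$

together with a self-concordant function F on int K that satisfies F(tz) = F(z) − ν log t. Such an F is a ν-barrier. Here K ⊂ ℝⁿ is a closed pointed convex cone, 𝓛 is an affine subspace meeting int K, and P is compact.

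Let z⁰ be the analytic center, the minimizer of F on 𝓛. An *ε-solution* is a point z ∈ P with

$$\langle c,z\rangle-\mathrm{opt}\le \varepsilon\,(\langle c,z^0\rangle-\mathrm{opt}).$$

The algorithm is given ν, c, 𝓛, z⁰ and opt. It learns about K and F through queries. A query is a pair (p,t) ∈ ℝⁿ × (0,∞), and the answer consists of:

- the values at p of F and of its Fenchel conjugate F\*, with all their derivatives at p when the value is finite;
- the point prox_{tF}(p) = argmin_z { tF(z) + ½‖z − p‖² };
- the Euclidean projection of p onto K.

In one *round* the algorithm makes Q queries simultaneously. All other computation is free.

A Newton step on the barrier costs one query, as does a proximal Newton step with an explicit nonsmooth term. The model also covers primal–dual, infeasible, long-step and higher-order methods. Restricting F to 𝓛 gives the classical setting of a barrier on a compact convex set, which is the setting of [3] with no nonsmooth term.

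### 1.2 Results

**Theorem 1.** There are absolute constants c₀, C, ν₀ > 0 such that the following hold for all ν ≥ ν₀ and 0 < ε ≤ 10⁻⁴.

**(a)** Let Q ≥ 1 and 0 < δ < 1. There is a distribution over instances with parameter ν, in dimension

$$n\le C\nu^2\log^2(1/\varepsilon)\,\log\big(Q\nu\log(1/\varepsilon)/\delta\big),$$

on which every randomized or quantum algorithm using at most c₀√ν log(1/ε) rounds outputs an ε-solution with probability at most δ.

**(b)** There is a dimension n ≤ Cν log²(1/ε) in which every deterministic algorithm making at most c₀√ν log(1/ε) queries fails on some instance with parameter ν.

**(c)** Short-step path-following finds an ε-solution of every instance with parameter ν using at most C√ν log(1/ε) queries.

The complexity is therefore **Θ(√ν log(1/ε))**, with no restriction relating ν and ε. Parts (a) and (b) are new. Part (c) is classical, apart from a short argument that removes the customary log ν.

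The second theorem concerns Phase I. For a convex set D containing x, let sym(x,D) be the supremum of the numbers a ≥ 0 with x − a(D − x) ⊂ D.

**Theorem 2.** Let ν ≥ ν₀, 0 < ε ≤ 10⁻⁸, Q ≥ 1 and 0 < δ < 1. There is a distribution over ν-barriers f on bounded domains, with a common starting point x⁰, such that

$$f(x^0)-\min f\le \nu\log(2/\varepsilon),\qquad \mathrm{sym}(x^0,\operatorname{dom}f)\ge \varepsilon/8,$$

and with the following property. Any algorithm using at most (c₀/2)√ν log(1/ε) rounds of Q queries to f and all its derivatives finds a point x with f(x) ≤ min f + 1 with probability at most δ.

This has two consequences.

- The bound O(√ν log(ν/sym)) for approximating the analytic center [1, 6] is optimal when sym is at most a small constant times 1/ν.
- Take ν = ν₀ and ε = 2e^{−Δ/ν₀}, with Δ large. Minimizing a self-concordant function from a point with gap at most Δ then requires **Ω(Δ)** queries. The damped Newton method uses O(Δ), so it is optimal in terms of Δ.

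The gap-dependent cost of Phase I discussed in [3] is thus inherent in the worst case. Also, the logarithm in the bound O(√(Δ log(DΔ))) of Dvurechensky and Nesterov [7] cannot be removed. In that bound D is the diameter of the initial level set in the local norm at x⁰.

### 1.3 Previous lower bounds

Earlier iteration lower bounds for interior-point methods restrict how the algorithm moves.

- Nesterov and Todd [8] showed that the primal–dual central path is nearly a geodesic. This gives Ω(√ν log(1/ε)) for primal–dual methods whose steps have bounded length in the local norm.
- Todd and Ye [9] proved an Ω(m^{1/3}) bound for a class of long-step methods on linear programs with m inequalities.
- Redundant Klee–Minty cubes [10] and tropical constructions [11, 12] give lower bounds for methods that stay in a neighborhood of the central path.

Oracle lower bounds for unrestricted higher-order methods are known for functions with Lipschitz derivatives in a fixed norm [13, 14]. The strongly convex functions with Lipschitz Hessian are self-concordant after scaling, but they admit faster methods [7]. To my knowledge, no lower bound of order √ν was known for unrestricted algorithms with a barrier oracle, even for constant ε.

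**Scope.** Theorem 1 concerns general barriers accessed through an oracle. It gives no lower bound for explicitly written linear or semidefinite programs. It does show that any improvement for them must use more than self-concordance, homogeneity and access to the operations listed above.

### 1.4 The idea

The hard instance resembles a slack chain dragged across a rough floor. Each link points in a hidden direction, which becomes visible only after the preceding link has been pulled. Moving a link a distance N costs about N units of energy, and the weights of the links fall by a constant factor every N links. Reducing the gap by a factor ε therefore requires discovering about N log(1/ε) links, one at a time.

The main task is to construct a barrier that hides the undiscovered links and has parameter O(N²), however long the chain is. We define it through its level sets. At height about N²e^{−s} above the boundary, links of weight below e^{−s} are blurred. Blurring one link costs O(N) in the barrier parameter. This cost decays with the weight of the link, and the total is O(N²).

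Several ingredients are borrowed:

- chain constructions, from Nemirovski–Yudin and Nesterov (see [15]);
- random hidden directions against parallel algorithms, from Nemirovski [16];
- the splitting of a chain into odd and even links to defeat proximal oracles, from Woodworth and Srebro [17];
- the quantum hybrid argument of [18], as used in [14].

Throughout, C denotes an absolute constant that may change from line to line. The notation a ≍ b means that a/b is bounded above and below by positive absolute constants. We write Dᵏh[v] for the k-th derivative of h in direction v.

## 2. Two families of univariate functions

Fix an integer N ≥ 32, and put

$$\mu(s)=Ne^{s/2}\quad(s<0),\qquad \mu(s)=0\quad(s\ge0).$$

Call a function h ∈ C^∞(ℝ²) *tame* if it has the following three properties, with C independent of N.

**(T0)** The function h(x,s) is even in x, and h_{xx} > 0. Also h(x,s) = x²/2 for |x| ≤ 1, and h(x,s) = h(x,0) for s ≥ 0.

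**(T1)** At every point,

$$e^s\big(|h_s|+|h_{ss}|+h_{xs}^2/h_{xx}\big)\le C\mu(s).$$

**(T2)** At every point and for every direction v = (ẋ,ṡ),

$$e^s|D^3h[v]|\le C\,(E^{3/2}+|\dot s|E),\qquad\text{where } E=e^sh_{xx}\dot x^2+\mu(s)\dot s^2 .$$

Property (T0) implies that h ≥ 0, and that h_x(x,s)·sign(x) ≥ 1 for |x| ≥ 1.

**Lemma 3.** There is a tame function ψ with 1 ≤ ψ_{xx} ≤ N + 1, such that ψ_{xx}(x,0) = N + 1 for x ∈ [2,3] and

$$A:=\psi_x(4,0)\in[N+4,\;3N+4].$$

*Proof.* **A bump function.** Fix a smooth χ: ℝ → [0,1] that vanishes outside [1,4], equals 1 on [2,3], and is monotone on [1,2] and on [3,4]. Put ζ = 1 − χ. Since ζ ≥ 0 and ζ″ is bounded, |ζ′| ≤ C√ζ. For m > 0 define

$$\sigma(m,u)=\frac{m\chi(u)}{1+m\zeta(u)}=\frac{1+m}{1+m\zeta(u)}-1 .$$

We need three facts about σ.

(i) We have 0 ≤ σ ≤ m, with σ = m on [2,3] and σ = 0 outside [1,4]. As a function of u, σ is nondecreasing for u ≤ 3 and nonincreasing for u ≥ 2.

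(ii) The function σ is nondecreasing in m, and |(m∂_m)ⁱσ| ≤ Cσ for i ≤ 3. Indeed, with ω = 1/(1+mζ) ∈ (0,1], we have m∂_mσ = ωσ and m∂_mω = −ω(1−ω).

(iii) We have

$$|\sigma_u|=(1+\sigma)\frac{m|\zeta'|}{1+m\zeta}\le C(1+\sigma)\sqrt{\frac m{1+m\zeta}}\le C(1+\sigma)^{3/2}.$$

The equality also gives |σ_u| ≤ Cm when m ≤ 1.

**Definition of ψ.** Let M(m) = ∫σ(m,u) du, so that m ≤ M(m) ≤ 3m. Fix a smooth η: ℝ → (−∞,0] with η(s) = s for s ≤ −1 and η(s) = 0 for s ≥ 0. From now on let

$$m=m(s)=Ne^{\eta(s)/2},\qquad \rho=\rho(s)=M(N)/M(m(s))\ge1 .$$

By (ii), the first three derivatives of log m and log ρ are bounded, and |∂_sⁱσ| ≤ Cσ for i ≤ 3. Define

$$\psi(x,s)=\frac{x^2}2+\rho^2\int_1^4\Big(\frac{|x|}\rho-w\Big)_+\sigma(m,w)\,dw .$$

Then ψ is smooth and ψ_{xx} = 1 + σ(m,|x|/ρ). This gives (T0), the claims about ψ_{xx}, and A = 4 + M(N).

For s ≥ 0 all s-derivatives vanish. Then (T1) is trivial, and (T2) follows from (iii) and e^s ≤ e^{3s/2}.

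**Estimates for s < 0.** Here m ≍ μ(s) and e^sρ² ≍ 1. By symmetry assume x ≥ 0. Put u = x/ρ and write σ = σ(m,u). Near the given point,

$$\psi=\tfrac12x^2+\Gamma(x,s)+Z(x,s),\qquad Z(x,s)=\rho^2\,\Pi(s,x/\rho),$$

where we choose

$$\begin{aligned}
&\Gamma=0, &&\Pi(s,u)=\int_1^4(u-w)_+\sigma(m,w)\,dw &&\text{if }u\le 5/2,\\
&\Gamma=M(N)x-\rho^2\!\int_1^4 w\,\sigma(m,w)\,dw,\quad &&\Pi(s,u)=\int_1^4(w-u)_+\sigma(m,w)\,dw &&\text{if }u>5/2.
\end{aligned}$$

The second line uses (u−w)₊ = u − w + (w−u)₊ and ρM(m) = M(N).

In both cases Γ_x is constant, and |∂_sⁱΓ| ≤ Cρ²m for 1 ≤ i ≤ 3. In both cases the integral defining Π involves only points w with σ(m,w) ≤ σ(m,u), by (i). Since also Π_{uu} = σ,

$$|\partial_s^i\partial_u^j\Pi|\le C\sigma\qquad(i\le3,\ j\le2).\tag{1}$$

If u > 4, then Z vanishes near the point. So in estimating Z we may assume u ≤ 4.

Put U = |ẋ|/ρ + |ṡ|. Along the direction v = (ẋ,ṡ), the j-th derivative of x/ρ is at most CU|ṡ|^{j−1} in absolute value, for j = 1, 2, 3. The chain rule and (1) give

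$$|Z_s|+|Z_{ss}|\le C\rho^2\sigma,\qquad |Z_{xs}|\le C\rho\sigma,\qquad |D^3Z[v]|\le C\rho^2\big(|\sigma_u|U^3+\sigma|\dot s|U^2\big).$$

The left side of (T1) is therefore at most C(m + σ + σ²/(1+σ)) ≤ Cm. This proves (T1).

For (T2), we have E ≍ (1+σ)ẋ²/ρ² + mṡ² and

$$e^s|D^3\psi[v]|\le C\big(|\sigma_u|U^3+\sigma|\dot s|U^2+m|\dot s|^3\big).$$

The last two terms are at most C|ṡ|E. For the first term there are two cases.

- If m ≥ 1, then (1+σ)U² ≤ CE. By (iii), |σ_u|U³ ≤ CE^{3/2}.
- If m ≤ 1, then (iii) gives |σ_u|U³ ≤ C(|ẋ|³/ρ³ + m|ṡ|³) ≤ C(E^{3/2} + |ṡ|E). ∎

The function ψ stiffens beyond a threshold, like a link pulled taut. Its conjugate softens beyond a threshold, and plays the role of friction.

**Lemma 4.** The function φ(p,s) = max_x { px − ψ(x,s) } is tame, and φ_p(A,0) = 4.

*Proof.* Since ψ_{xx} ≥ 1, the maximizer x is the unique solution of p = ψ_x(x,s), and it is a smooth function of (p,s). Property (T0) and the identity φ_p(A,0) = 4 follow.

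Differentiation gives

$$\phi_{pp}=\frac1{\psi_{xx}},\qquad \phi_s=-\psi_s,\qquad \phi_{ps}=-\frac{\psi_{xs}}{\psi_{xx}},\qquad \phi_{ss}=-\psi_{ss}+\frac{\psi_{xs}^2}{\psi_{xx}} .$$

Hence (T1) for ψ implies (T1) for φ.

Given a direction (ṗ,ṡ), put ẋ = (ṗ − ψ_{xs}ṡ)/ψ_{xx}. The maximizer at (p+tṗ, s+tṡ) is x + tẋ + O(t²). Moving a maximizer by O(t²) changes the value by O(t⁴), so

$$\phi(p+t\dot p,\,s+t\dot s)=(p+t\dot p)(x+t\dot x)-\psi(x+t\dot x,\,s+t\dot s)+O(t^4).$$

Thus D³φ[(ṗ,ṡ)] = −D³ψ[(ẋ,ṡ)]. By (T1),

$$e^s\psi_{xx}\dot x^2\le 2e^s\phi_{pp}\dot p^2+C\mu(s)\dot s^2 .$$

So (T2) for ψ implies (T2) for φ. ∎

## 3. A barrier whose parameter is independent of the number of terms

Let x₁, x₂, … be orthonormal coordinates on a finite-dimensional Euclidean space. Give coordinate j a weight w_j > 0 and a function h_j. The function h_j is φ or ψ for j in an index set J, and is x²/2 otherwise. Assume that

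$$\sum_{j\in J}\mu(s+\log w_j)\le4N^2\qquad\text{for all }s\in\mathbb R.\tag{2}$$

Let θ = C₁N², where C₁ ≥ 4 is a sufficiently large absolute constant. Define

$$f(x)=\sum_jw_jh_j(x_j,0),\qquad H(x,s)=\sum_jw_jh_j(x_j,\,s+\log w_j),\qquad G(x,s)=H(x,s)+\theta e^{-s}.$$

**Lemma 5.** For y > f(x), the equation G(x,s) = y has a unique solution s = S(x,y). The function B = θS is smooth, has positive definite Hessian, and tends to +∞ at the boundary of {y > f(x)}. Along every line,

$$|B'''|\le C(B'')^{3/2},\qquad (B')^2\le3\theta B''.$$

*Proof.* **Estimates for G.** For a direction v = (ẋ,ṡ), put

$$X=e^s\,\dot x^{\mathsf T}H_{xx}\dot x,\qquad \mathcal E=X+\theta\dot s^2 .$$

Note that e^sw_j = e^{s+log w_j}. So (T1), (2) and the Cauchy–Schwarz inequality give

$$e^s(|H_s|+|H_{ss}|)\le CN^2,\qquad e^s|\langle H_{xs},\dot x\rangle|\le CN\sqrt X .$$

These constants do not depend on C₁. If C₁ is large enough, it follows that

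$$\tfrac12\theta\le-e^sG_s\le\tfrac32\theta,\qquad \tfrac12\mathcal E\le e^sD^2G[v]\le\tfrac32\mathcal E.\tag{3}$$

For j ∈ J, let E_j be the quantity E of (T2) for h_j at the point (x_j, s + log w_j). By (2), ∑E_j ≤ 𝓔. Also |ṡ| ≤ √𝓔. Hence

$$e^s|D^3G[v]|\le C\sum_{j\in J}\big(E_j^{3/2}+|\dot s|E_j\big)+\theta|\dot s|^3\le C\mathcal E^{3/2}.\tag{4}$$

**Existence of S.** By (3) and (T0), G(x,·) decreases strictly from +∞ to f(x). So S exists, is unique, and is smooth by the implicit function theorem.

If S(x,y) ≤ s₀, then y − f(x) ≥ G(x,s₀) − f(x). The right side is continuous and positive in x. Therefore S tends to +∞ at the boundary.

**Derivatives of B.** Restrict S to a line with direction (ẋ,ẏ), and take v = (ẋ,S′). Differentiating G(x,S) = y twice and three times gives

$$D^2G[v]+G_sS''=0,\qquad D^3G[v]+3\,\nabla^2G[v,(0,1)]\,S''+G_sS'''=0 .$$

By (3) and the first identity, 𝓔/3 ≤ B″ ≤ 3𝓔. In particular,

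$$(B')^2=\theta^2(S')^2\le\theta\mathcal E\le3\theta B''.$$

If B″ = 0, then ẋ = 0 and S′ = 0, which forces ẏ = 0. So the Hessian of B is positive definite.

By (3), ∇²G is positive definite, and Cauchy–Schwarz gives e^s|∇²G[v,(0,1)]| ≤ (3/2)√(θ𝓔). The second identity, with (3) and (4), now yields

$$|B'''|\le2\Big(C\mathcal E^{3/2}+\tfrac92\sqrt{\theta\mathcal E}\cdot\frac{3\mathcal E}\theta\Big)\le C\mathcal E^{3/2}\le C(B'')^{3/2}.\qquad∎$$

Three further properties follow directly from the definition of B.

**(B1)** We have B(−x,y) = B(x,y) ≥ θ log(θ/y), with equality at x = 0.

**(B2)** Replacing some of the h_j by x²/2 does not change the value of B, finite or infinite, at points where |x_j| ≤ 1 for all the replaced indices.

**(B3)** We have ∂B/∂x_j = (θ/|G_s|) · w_j · ∂_x h_j(x_j, S + log w_j).

We now intersect with a ball and pass to the conic hull, following [1, §5.1]. Put ϑ = 3θ + 1. For R ≥ 1 define

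$$\Phi(x,y)=B(x,y)-\log(R^2-\|x\|^2),\qquad \widehat\Phi(x,y,\tau)=\Phi(x/\tau,\,y/\tau)-4\vartheta\log\tau .$$

The domain of $\widehat\Phi$ is the open convex cone {τ > 0, ‖x‖ < Rτ, y > τf(x/τ)}. Its closure is pointed.

**Lemma 6.** Along every line, (Φ′)² ≤ ϑΦ″ and $|\widehat\Phi'''|\le C(\widehat\Phi'')^{3/2}$. The function $\widehat\Phi$ has positive definite Hessian and tends to +∞ at the boundary of its domain.

*Proof.* The function −log(R² − ‖x‖²) is a 1-barrier. With Lemma 5, this gives (Φ′)² ≤ ϑΦ″ and |Φ‴| ≤ C(Φ″)^{3/2}.

Move along a line with parameter t, and put κ = τ̇/τ at t = 0. The point (x,y)/τ then moves along a line with parameter t/(1+κt). Let g be the restriction of Φ to that line. At t = 0,

$$\widehat\Phi''=g''-2\kappa g'+4\vartheta\kappa^2,\qquad \widehat\Phi'''=g'''-6\kappa g''+6\kappa^2g'-8\vartheta\kappa^3 .$$

Since |g′| ≤ √(ϑg″), we have $\widehat\Phi''\ge \tfrac12g''+2\vartheta\kappa^2$. This proves positive definiteness. It also bounds each of the four terms of $\widehat\Phi'''$ by $C(\widehat\Phi'')^{3/2}$.

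At boundary points with τ > 0, the function tends to +∞ by Lemma 5 and (B1). As τ → 0 with y bounded, (B1) gives

$$\widehat\Phi\ge\theta\log(\theta\tau/y)-2\log R-4\vartheta\log\tau\to+\infty.\qquad∎$$

## 4. The hard instances

Write φ(x) = φ(x,0) and ψ(x) = ψ(x,0). Recall that ψ′(4) = A, φ′(A) = 4 and N ≤ A ≤ 4N. Define

$$\xi=\sqrt{\frac{A^2+16}2},\quad \alpha=\frac{A-4}{2\xi},\quad \beta=\frac{A+4}{2\xi},\quad \lambda=\frac{A^2+8A-16}{2\xi},\quad q=\frac{A^2-8A-16}{A^2+8A-16}.$$

Direct calculation gives

$$\alpha^2+\beta^2=1,\quad \xi(\alpha+\beta)=A,\quad \xi(\beta-\alpha)=4,\quad 4\alpha+A\beta=\lambda,\quad 4\beta-A\alpha=-q\lambda,\tag{5}$$

and

$$\lambda\xi\le A^2,\qquad 8/A\le1-q\le16/A,\qquad e^{-32/N}\le q\le e^{-2/N}.\tag{6}$$

**The chain.** Let v₀, …, v_T be unit vectors in ℝᵈ. The vector v₀ is fixed, and the others are hidden. The integers T and d are chosen in Section 5.

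The variable x consists of blocks x_i = (x_i⁻, x_i⁺) ∈ ℝᵈ × ℝᵈ, for 1 ≤ i ≤ T+1. For i ≤ T, the vectors

$$a_i=(\alpha v_{i-1},\ \beta v_i),\qquad b_i=(\beta v_{i-1},\ -\alpha v_i)$$

are orthonormal. Let x_i^⊥ be the component of x_i orthogonal to both. Put

$$g_i(x_i)=\phi(\langle a_i,x_i\rangle)+\psi(\langle b_i,x_i\rangle)+\tfrac12\|x_i^\perp\|^2,\qquad w_i=q^{i-1}\qquad(i\le T).$$

For the last block, put g_{T+1} = ½‖·‖² and w_{T+1} = q^Tλ/ξ.

Let x^{(1)} collect the odd blocks and x^{(2)} the even blocks. Let f₁(x^{(1)}) and f₂(x^{(2)}) be the sums of w_ig_i over odd and even i respectively, and let f = f₁ + f₂.

**The cone and its barrier.** In each block i ≤ T, complete a_i, b_i to an orthonormal basis. Then f₁ and f₂ have the form considered in Section 3. Condition (2) holds because, by (6), its left side is at most

$$2N\sum_{l\ge0}q^{l/2}\le\frac{2N}{1-e^{-1/N}}\le4N^2 .$$

Take R = ξ√(2T+2), and let $\widehat\Phi_1,\widehat\Phi_2$ be the resulting functions. Write z = (x, y₁, y₂, τ₁, τ₂), so that n = 2d(T+1) + 4. Define

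$$F(z)=\frac{\nu}{8\vartheta}\Big(\widehat\Phi_1(x^{(1)},y_1,\tau_1)+\widehat\Phi_2(x^{(2)},y_2,\tau_2)\Big),\qquad K=\overline{\operatorname{dom}F}.$$

Then F(tz) = F(z) − ν log t. By Lemma 6, F is self-concordant once ν/(8ϑ) exceeds an absolute constant. This holds whenever

$$\nu\ge C_2N^2,\tag{7}$$

for a suitable absolute constant C₂.

**The affine data.** Let x_i\* = ξ(v_{i−1}, v_i) for i ≤ T, and x\*_{T+1} = (ξv_T, 0). By (5), x_i\* = Aa_i + 4b_i for i ≤ T. Hence Y := f(x\*) does not depend on the hidden vectors. Set

$$\mathcal L=\{z:\ x_i^+=x_{i+1}^-\ (1\le i\le T),\ \ y_1+y_2=Y,\ \ \tau_1=\tau_2=1\},\qquad \langle c,z\rangle=-\langle v_0,x_1^-\rangle .$$

The set P = K ∩ 𝓛 consists of the points of 𝓛 with ‖x^{(j)}‖ ≤ R and y_j ≥ f_j(x^{(j)}) for j = 1, 2. It is compact.

By (B1) and strict convexity, the analytic center z⁰ has x = 0 and y₁ = y₂ = Y/2. By Lemma 6,

$$F|_{\mathcal L}\ \text{is a }(\nu/4)\text{-barrier}.\tag{8}$$

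**Lemma 7.** The optimal value is −ξ, so the relative gap of z ∈ P is γ(z) = 1 − ⟨v₀,x₁⁻⟩/ξ. If z ∈ P, T ≥ k + N, and |⟨b_i,x_i⟩| ≤ 1 for all k < i ≤ T, then γ(z) ≥ qᵏ/100.

*Proof.* By (5), for i ≤ T,

$$w_i\nabla g_i(x_i^*)=q^{i-1}(4a_i+Ab_i)=\lambda\,(q^{i-1}v_{i-1},\ -q^iv_i).$$

The last block has weighted gradient λ(q^Tv_T, 0). When x_i⁺ = x_{i+1}⁻ for all i ≤ T, the inner product with x telescopes:

$$\langle\nabla f(x^*),x\rangle=\lambda\langle v_0,x_1^-\rangle .$$

For z ∈ P we have f(x) ≤ Y = f(x\*). Therefore

$$\lambda\xi\,\gamma(z)\ \ge\ f(x)-f(x^*)-\langle\nabla f(x^*),x-x^*\rangle\ \ge\ 0.\tag{9}$$

The point z\* ∈ 𝓛 with x = x\* and y_j = f_j(x\*^{(j)}) is feasible and has γ = 0. So it is optimal.

The middle expression in (9) is a weighted sum of nonnegative univariate Bregman divergences, one for each coordinate. For |t| ≤ 1, Lemma 3 gives

$$\psi(t)-\psi(4)-\psi'(4)(t-4)=\int_t^4(u-t)\,\psi''(u)\,du\ \ge\ \int_2^3\psi''(u)\,du\ \ge\ N .$$

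Keep only the coordinates b_i with k < i ≤ T. By (6),

$$\gamma(z)\ge\frac N{A^2}\,q^k\,\frac{1-q^{T-k}}{1-q}\ge\frac N{A^2}\,q^k\cdot\frac34\cdot\frac A{16}\ge\frac3{256}\,q^k\ge\frac{q^k}{100}.\qquad∎$$

In particular, the data c, 𝓛, z⁰ and opt are the same for every choice of the hidden vectors.

## 5. Each round reveals one link

For 0 ≤ k ≤ T, define F_k in the same way as F, but with φ and ψ replaced by x²/2 in all blocks i > k. It is a self-concordant, logarithmically homogeneous barrier for its own cone. It depends only on v₀, …, v_k.

For p ∈ ℝⁿ, let p_i denote the part of p in the position of block x_i. Call p *k-blind* if

$$|\langle a_i,p_i\rangle|\le\frac{\|p_i\|}{2R}\quad\text{and}\quad|\langle b_i,p_i\rangle|\le\frac{\|p_i\|}{2R}\qquad\text{for all }k<i\le T .$$

This property is invariant under scaling of p.

**Lemma 8.** If p is k-blind, then F and F_k give the same answer to every query (p,t).

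*Proof.* For a point z with τ₁, τ₂ > 0, put u_i = x_i/τ, where τ = τ₁ for odd i and τ = τ₂ for even i. Let Ω be the open set of such z for which

$$|\langle a_i,u_i\rangle|<1\quad\text{and}\quad|\langle b_i,u_i\rangle|<1\qquad\text{for all }k<i\le T .$$

By (B2), F = F_k on Ω as extended-valued functions. On the domain of either function, ‖u_i‖ < R for all i.

**The barrier.** If p lies in either domain, blindness gives p ∈ Ω, so the two functions agree near p. Otherwise both equal +∞ at p.

**The conjugate and the proximal map.** We first prove a claim.

*Claim. Let F̃ be F or F_k, let κ ≥ 0, and let p be k-blind. If κz + ∇F̃(z) = p, then z ∈ Ω.*

Fix k < i ≤ T. By (B3) and the form of the ball barrier, there are numbers λ₁ ≥ 0, λ₂ > 0 and s, common to the whole block, such that

$$\langle e,p_i\rangle=\lambda_1\langle e,u_i\rangle+\lambda_2\,\partial_xh_e(\langle e,u_i\rangle,s)$$

for each basis vector e of block i. Here h_e is the function attached to e in F̃.

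On the complement of a_i and b_i these functions are quadratic. So p_i^⊥ = (λ₁+λ₂)u_i^⊥, and ‖p_i^⊥‖ < (λ₁+λ₂)R.

Blindness gives ‖p_i^⊥‖ ≥ ‖p_i‖/2. Thus for e ∈ {a_i, b_i},

$$|\langle e,p_i\rangle|\le\frac{\|p_i\|}{2R}\le\frac{\|p_i^\perp\|}R<\lambda_1+\lambda_2 .$$

If |⟨e,u_i⟩| ≥ 1, then (T0) would give |⟨e,p_i⟩| ≥ λ₁ + λ₂, a contradiction. This proves the claim.

By the claim, the equations κz + ∇F(z) = p and κz + ∇F_k(z) = p have the same solutions. Moreover, F = F_k near any solution.

Take κ = 0. The gradient of a logarithmically homogeneous self-concordant barrier is a diffeomorphism from its domain onto the domain of its conjugate [1, §2.4]. So either both conjugates are infinite at p, or they agree near p.

Take κ = 1/t, with the blind vector p/t in place of p. This gives prox_{tF}(p) = prox_{tF_k}(p).

**The projection.** As t ↓ 0, the proximal map of a proper closed convex function converges to the projection onto the closure of its domain [19, Ch. 23]. So the two projections agree as well. ∎

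### Proof of Theorem 1(a)

**Parameters.** Take ν₀ = 32²C₂, and set

$$N=\big\lfloor\sqrt{\nu/C_2}\big\rfloor,\qquad r=\Big\lfloor\frac N{128}\log\frac1\varepsilon\Big\rfloor,\qquad T=r+1+N,\qquad d=\Big\lceil8R^2\log\frac{100\,T^3Q}{\delta^2}\Big\rceil .$$

Then (7) holds, and r ≥ c₀√ν log(1/ε) for an absolute constant c₀ > 0. Since R² = O(N²T), the dimension is as stated. We show that r rounds do not suffice.

We have r + 1 < (N/64) log(1/ε). By (6),

$$q^{r+1}/100>\sqrt\varepsilon/100\ge\varepsilon .$$

A feasible point has ‖x_i‖ ≤ R. If it is (r+1)-blind, it therefore satisfies the hypothesis of Lemma 7 with k = r+1. Hence

$$\text{no }(r+1)\text{-blind point is an }\varepsilon\text{-solution}.\tag{10}$$

**The distribution.** Choose v₁, …, v_T independently and uniformly on the unit sphere. A uniform unit vector v ∈ ℝᵈ satisfies Pr(|⟨v,w⟩| > t‖w‖) ≤ 2e^{−dt²/2} for each fixed w.

By Cauchy–Schwarz and α² + β² = 1, a point p is k-blind provided that, for all k < i ≤ T,

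$$|\langle v_{i-1},p_i^-\rangle|\le\frac{\|p_i^-\|}{2R}\qquad\text{and}\qquad|\langle v_i,p_i^+\rangle|\le\frac{\|p_i^+\|}{2R}.$$

These conditions involve only v_k, …, v_T. So for k ≥ 1 and any p independent of those vectors,

$$\Pr(p\text{ is not }k\text{-blind})\le4Te^{-d/(8R^2)}\le\pi_0:=\frac{\delta^2}{25T^2Q}.\tag{11}$$

**Randomized algorithms.** Fix the random seed. Consider a simulated run in which round k is answered using F_k.

In this run, the queries of round k depend only on v₀, …, v_{k−1}, and the output depends only on v₀, …, v_r. By (11), except with probability at most (rQ+1)π₀ ≤ δ, every query of round k is k-blind for each k, and the output is (r+1)-blind.

In that event, Lemma 8 and induction on k show that the true run coincides with the simulated run. By (10), the output is not an ε-solution.

**Quantum algorithms.** Here queries range over a fixed countable set, and the oracle reversibly adds a fixed finite encoding of the answer to a register. Let 𝒰 and 𝒰_k be the unitaries that answer Q queries using F and F_k respectively.

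In the simulated run, the state Ψ_k just before round k depends only on v₀, …, v_{k−1}. By Lemma 8, 𝒰 and 𝒰_k agree on basis states whose queries are all k-blind. So (11) gives

$$\mathbb E\,\|(\mathcal U-\mathcal U_k)\Psi_k\|^2\le4Q\pi_0 .$$

By telescoping, the final states of the true and simulated runs differ in norm by at most ∑_k ‖(𝒰 − 𝒰_k)Ψ_k‖. This sum has expectation at most 2r√(Qπ₀).

The simulated run succeeds with probability at most π₀, by (10) and (11). The probability of any measurement event differs between two unit states by at most twice their distance. So the true run succeeds with probability at most

$$\pi_0+4r\sqrt{Q\pi_0}\le5T\sqrt{Q\pi_0}=\delta.\qquad∎$$

### Proof of Theorem 1(b)

Use the same N, r and T, with d = 2r + 3.

After the k-th query, choose v_k orthogonal to the parts p_k⁺ and p_{k+1}⁻ of all queries so far, and answer using F_k. After the output, choose each remaining v_j orthogonal to the parts p_j⁺ and p_{j+1}⁻ of all the queries and of the output. Each choice is subject to at most 2r + 2 linear conditions, so it is possible.

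The k-th query is then k-blind. By Lemma 8, all the answers are correct for the final F. The output is (r+1)-blind, so by (10) it is not an ε-solution. The dimension is 2d(T+1) + 4 = O(ν log²(1/ε)). ∎

## 6. The matching upper bound

We prove Theorem 1(c). Work within 𝓛, and write ‖·‖_z and ‖·‖\*_z for the local norm of F and its dual. Let z(t) minimize t⟨c,·⟩ + F, and let Γ₀ = ⟨c,z⁰⟩ − opt. We may assume Γ₀ > 0.

The scheme of [15, §4.2] starts from t₀ = 0 and z₀ = z⁰. It sets

$$t_{k+1}=t_k+\frac{5}{36\,\|c\|^*_{z_k}}$$

and takes one Newton step for t_{k+1}⟨c,·⟩ + F. As shown there, for k ≥ 1 it maintains

$$\|t_kc+\nabla F(z_k)\|_{z_k}^*\le\frac19,\qquad t_{k+1}\ge\Big(1+\frac1{8\sqrt\nu}\Big)t_k,\qquad \langle c,z_k\rangle-\mathrm{opt}\le\frac{2\nu}{t_k}.$$

It therefore suffices to show that t_k ≥ ν/Γ₀ after O(√ν) steps. We use a Cauchy–Schwarz argument in the style of [7, 20].

For t ∈ [t_k, t_{k+1}], the Newton decrement at z_k is at most 1/9 + 5/36 = 1/4. The standard self-concordance estimates [15, §4.1] then give ‖z(t) − z_k‖_{z_k} ≤ 1/3, and hence ‖c‖\*_{z(t)} ≥ (2/3)‖c‖\*_{z_k}.

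The derivative of ⟨c,z(t)⟩ is −(‖c‖\*_{z(t)})². It follows that

$$(t_{k+1}-t_k)\,\langle c,\,z(t_k)-z(t_{k+1})\rangle\ge(5/54)^2>1/121 .$$

Take square roots, sum over the first k steps, and apply Cauchy–Schwarz. This gives t_kΓ₀ ≥ k²/121, so ⌈11√ν⌉ steps suffice. ∎

## 7. Phase I and the damped Newton method

We prove Theorem 2 by a projective change of variables, as in Karmarkar's potential function. Take the instances of Theorem 1(a) for accuracy √ε.

**The function.** On the linear span of 𝓛 we have τ₁ = τ₂ =: τ. On this span define the linear forms

$$\gamma(z)=\tau-\langle v_0,x_1^-\rangle/\xi,\qquad \ell(z)=\frac{\gamma(z)+\varepsilon\tau}{1+\varepsilon}.$$

Let 𝓛′ be the affine subspace of the span on which ℓ = 1. It contains z⁰ and does not depend on the hidden vectors.

On P we have ℓ ≥ ε/2. The only point of K in the span with τ = 0 is the origin. So

$$P':=K\cap\mathcal L'=\{z/\ell(z):z\in P\}$$

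is compact. The function in Theorem 2 is f = F|_{𝓛′}, which is a ν-barrier for P′. The starting point is z⁰.

**The initial gap.** For z in the relative interior of P, homogeneity gives

$$f(z/\ell(z))=F(z)+\nu\log\ell(z)\ge F(z^0)+\nu\log\ell(z).\tag{12}$$

Hence f(z⁰) − min f ≤ ν log(2/ε).

**Symmetry.** If z ∈ P, then 4z⁰ − z ∈ K. Indeed, its j-th factor is

$$(-x^{(j)},\,y_j,\,1)+(0,\ 2(Y-y_j),\ 2),$$

and both summands lie in the j-th factor of K. It follows that (8/ε)z⁰ − z′ ∈ K for all z′ ∈ P′. So z⁰ − (ε/8)(z′ − z⁰) ∈ P′, and sym(z⁰, dom f) ≥ ε/8.

**Near-minimizers solve the conic program.** By (8), exp(−4F/ν) is positive and concave on the relative interior of P. At z_ε = (1−ε)z\* + εz⁰ we therefore have

$$F(z_\varepsilon)\le F(z^0)+\frac\nu4\log\frac1\varepsilon,\qquad \ell(z_\varepsilon)\le2\varepsilon .$$

Thus min f ≤ F(z⁰) + ν log(2ε^{3/4}).

Suppose that z′ ∈ P′ satisfies f(z′) ≤ min f + 1, and put z = z′/τ(z′) ∈ P. By (12), ℓ(z) ≤ 2e^{1/ν}ε^{3/4}. Hence

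$$\gamma(z)\le2\ell(z)\le11\,\varepsilon^{3/4}\le\sqrt\varepsilon .$$

So z is a √ε-solution of the conic program. Each query to f can be answered by one query to F, and Theorem 1(a) completes the proof. ∎
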